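\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bth}{\boldsymbol\theta}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\step}[2]{\par\medskip\noindent{\bf Step #1} #2.\par\smallskip}

\title[Quantization of type II blow up]{Quantization of type II blow up for the four dimensional energy critical heat equation without symmetry}
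\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $u$ solve $\pa_tu=\Delta u+u^3$ on $\R^4$ and blow up at a finite time $T$ while staying bounded in $\dot H^1$. We assume nothing on its symmetry, its sign, or the number and nature of its bubbles. We prove that the bubbles lie within a distance
$$\lambda(t)\lesssim \frac{T-t}{|\log(T-t)|^{1/2}}$$
of the singular point, and that the asymptotic profile $u^*$ is continuous with $\Delta u^*\in L^2_{loc}$. Moreover the speed is quantized: the order of vanishing of $\lambda$ at $T$ is either infinite or equal to $\frac12+(k-\frac12)\nu$, where $k\geq1$ is an integer and $\nu$ belongs to a finite set depending only on the $\dot H^1$ bound.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Setting of the problem}
This paper is about the singularities of
\begin{equation}\label{heat}
\pa_tu=\Delta u+u^3,\qquad (t,x)\in(0,T)\times\R^4,\qquad u(0)\in\dot H^1.
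\end{equation}
This is the $L^2$ gradient flow of the scale invariant energy
$$E(u)=\frac12\int|\nabla u|^2-\frac14\int u^4 .$$
We call \emph{steady state} a solution $W\in\dot H^1$ of $\Delta W+W^3=0$. Steady states are smooth and $O(|x|^{-2})$, and the nonzero ones satisfy
$$\int|\nabla W|^2=\int W^4=4E(W)\geq4E(Q)=\frac{32\pi^2}3,\qquad Q(x)=\Big(1+\frac{|x|^2}8\Big)^{-1}.$$
There are infinitely many sign changing ones \cite{Di,DMPP}. They are not classified, and they are not known to be nondegenerate in general.

Filippas, Herrero and Vel\'azquez \cite{FHV} predicted that radial solutions can concentrate a copy of $Q$ at the scales
\begin{equation}\label{fhv}
\lambda(t)\sim\frac{(T-t)^k}{|\log(T-t)|^{2k/(2k-1)}},\qquad k=1,2,\dots
\end{equation}
Schweyer \cite{Sc} gave the first construction, for $k=1$, and showed that the remainder $u^*$ left at time $T$ satisfies $\Delta u^*\in L^2$. Blow up at several points was then obtained in \cite{DMWZ}, and the case $k=2$ in \cite{LSW}. Schweyer conjectured a quantized sequence of speeds beginning with his own, and named the classification of type II blow up, with and without symmetry, as the main open problem.

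The rigidity results in the literature mostly concern high dimensions, where this phenomenon does not occur; see \cite{CMR,WW,KM,JK}. Miura, Takahashi and Zhou \cite{MTZ} proved that no solution of the energy critical equation blows up with bounded $\dot H^1$ norm in dimension six or more. In dimension four, the general result is the bubble decomposition of Aryan \cite{A}. It is qualitative: the bubbles are smaller than $\sqrt{T-t}$, but it gives no rate. Our aim is to obtain rates in this generality.

\subsection{Statement of the result}
A point $x_0$ is \emph{singular} if $u$ is unbounded in every neighbourhood of $(T,x_0)$. We measure the size of the group of bubbles at $x_0$ by
\begin{equation}\label{deflambda}
\lambda(t)=\inf\Big\{r\geq0:\ \int_{r<|x-x_0|<\sqrt{T-t}}u^4(t,x)\,dx\leq1\Big\}.
\end{equation}
The only role of the number $1$ is to be well below $\int Q^4$. For the radial solutions above, $\lambda(t)$ is comparable to the scale of the bubble.

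\begin{theorem}[Quantization of type II blow up]\label{main}
For every $K>0$ there is a finite set $\mathcal N\subset[1,\infty)$ with the following property. Let $u$ be a maximal solution of \eqref{heat} with
$$T<\infty,\qquad\sup_{t<T}\|\nabla u(t)\|_{L^2}\leq K .$$
Then the set of singular points is finite and nonempty, and $u(t)\rightharpoonup u^*$ in $\dot H^1$ as $t\to T$. At every singular point $x_0$ the following holds.

\emph{(i) Universal bound on the speed.} As $t\to T$,
\begin{equation}\label{speed}
\lambda(t)\lesssim\frac{T-t}{|\log(T-t)|^{1/2}},\qquad \|u(t)\|_{L^\infty}\gtrsim\frac{|\log(T-t)|^{1/2}}{T-t}.
\end{equation}

\emph{(ii) Regularity of the asymptotic profile.} $u^*$ is continuous, $\Delta u^*\in L^2_{loc}$, and $u(t,x)\to u^*(x_0)$ as $(t,x)\to(T,x_0)$ with $|x-x_0|\geq\sqrt{T-t}$.

\emph{(iii) Quantization.} Let
$$\beta=\sup\{a:\ \lambda(t)=O((T-t)^a)\}.$$
Then either $\beta=\infty$, or
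\begin{equation}\label{quant}
\beta=\frac12+\Big(k-\frac12\Big)\nu\quad\mbox{for some integer }k\geq1\mbox{ and some }\nu\in\mathcal N .
\end{equation}

\emph{(iv) Non integer exponents.} If $\beta$ is finite and is not an integer, then along some sequence $t_n\to T$ the functions $\lambda(t_n)u(t_n,x_0+\lambda(t_n)\,\cdot)$ converge weakly to a steady state $W$, possibly zero, with $\int W^3=0$.
\end{theorem}

\noindent{\it Comments on the result}

\smallskip
{\it 1.} Excited and degenerate bubbles, towers and collisions are all allowed. By (i), the solution of \cite{Sc} has the smallest exponent among all of them, and by (ii) the regularity of its remainder is a general fact. The exponents \eqref{quant} form a discrete set, so there is a gap above $\beta=1$. The value $\nu=1$ gives the powers in \eqref{fhv}. For radial solutions the limit in (iv) would be a rescaling of $\pm Q$, so that $\beta$ is an integer or is infinite.

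\smallskip
{\it 2.} The theorem is not a complete classification. It identifies the order of $\lambda$ and not an equivalent, and we do not claim that the power $\frac12$ in \eqref{speed} is optimal. We do not know whether $\nu>1$ or $\beta=\infty$ occur. Inner bubbles may be much smaller than $\lambda$, and solutions with unbounded $\dot H^1$ norm are not considered.

\smallskip
{\it 3.} The bubbles feel the rest of the solution through a single number, its value $b$ at the singular point. Their energy is then essentially $E(v)-b\int v^3$. We show that, near an arbitrary bubble tree, this functional can be as large as its gradient only at finitely many powers of the coupling constant. This is modelled on the characteristic exponents of Kurdyka, Mostowski and Parusi\'nski \cite{KMP}, and the finite dimensional reduction follows Simon \cite{Si}. The dynamical part uses the energy and the Pohozaev identity of Giga and Kohn \cite{GK}. The closest precedent for (ii) is the work of Rupflin, Waldron and Woodward \cite{RWW} on the harmonic map flow. They use an outer scale similar to \eqref{deflambda}, and deduce the continuity of the limit map from a Gaussian \L ojasiewicz inequality when only one bubble forms.

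\smallskip
{\it 4.} With several bubbles, the reduced energy has an expansion in powers and logarithms of the ratios of scales, which need not converge. We prove that it is nevertheless definable in an o-minimal structure. For expansions without logarithms see \cite{KRS}; the general question is discussed in \cite{Sp3}. Our proof uses Ilyashenko's Phragm\'en--Lindel\"of principle \cite{I}, towers of Hardy fields like those of \cite{Sp2,GKS}, orders of magnitude at a nonstandard zero as in \cite{Wi}, and a theorem of Lion \cite{L}.

\medskip
Section \ref{sectree} contains the estimate near bubble trees, and Section \ref{secdec} transfers it to the flow. We prove (i) and (ii) in Section \ref{seclyap}, and (iii) and (iv) in Section \ref{secquant}. The appendices deal with the necks between bubbles and with o-minimality.

\medskip
\noindent{\bf Notations.} We write $\Lambda f=f+y\cdot\nabla f$ and
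$$\cL=\Delta-\tfrac12\Lambda,\qquad\rho=e^{-|y|^2/4}.$$
The symbols $\la\cdot,\cdot\ra$ and $\|\cdot\|$ without index refer to $L^2(\rho\,dy)$. In this space $-\cL$ is self adjoint, and its eigenfunctions are polynomials of degree $j\geq0$, with eigenvalue $\frac{j+1}2$. We fix a smooth radial function $0\leq\chi\leq1$, equal to $1$ on $B_1$ and supported in $B_2$. We pass to subsequences without changing notation.

\section{An energy estimate near bubble trees}\label{sectree}

This section is purely elliptic. Its aim is the following proposition.

\begin{proposition}[Characteristic exponents]\label{static}
For every $K$ there is a finite set $\Sigma\subset(0,1)$ with the following property. Let $V_n\in C_c^\infty(\R^4)$, $\e_n\in\R$, $\delta_n\to0^+$, $L_n=|\log\delta_n|$ and $f_n=\Delta V_n+V_n^3+3\e_nV_n^2$. Assume that $V_n$ is supported in $\{|x|\leq\delta_n^{-C}\}$ for some $C$, that $V_n\rightharpoonup W$, that $E(V_n)\to E_*$, and that
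\begin{equation}\label{classB}
\|\nabla V_n\|_{L^2}\leq K,\qquad\int_{|x|>1}V_n^4\leq2,
\end{equation}
$$\|f_n\|_{L^2}\lesssim\delta_nL_n^{1/6},\qquad\eta_n:=\|f_n\|_{\dot H^{-1}}+|\e_n|(1+\|V_n\|_{L^2})=o(\sqrt{\delta_n}).$$
Then:

\emph{(a)} $\int V_n^3=\int W^3+o(1)+O(\eta_n\|V_n\|_{L^2})$.

\emph{(b)} If $|\e_n|\lesssim\delta_nL_n^{2/3}$, then $E(V_n)-E_*=o(\delta_n)$.

\emph{(c)} If $\log|\e_n|/\log\delta_n\to\kappa\in(0,1)\setminus\Sigma$ and $|\e_n\int V_n^3|\lesssim\delta_n$, then $E(V_n)-E_*$ and $\e_n\int V_n^3$ are both $o(\delta_n)$.
\end{proposition}

\subsection{Dulac maps and necks}
Let $\Omega_c=\{\ell\in\mathbb C:\re\ell>c+|\operatorname{Im}\ell|^{1/3}\}$.

\begin{definition}
Let $B$ be a ball in a complexified Banach space. A Banach valued map $h(x,\ell_1,\dots,\ell_k)$ is a \emph{Dulac map} if it is bounded and holomorphic on $B\times\Omega_c^k$, is real at real points, and has for each $i$ an asymptotic expansion
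$$h\sim h_0+\sum_{j\geq1}e^{-j\ell_i}\sum_{m\leq m_j}\ell_i^m\,h_{jm}\qquad\mbox{as }\ell_i\to+\infty\mbox{ in }\R .$$
The expansion must be uniform in the other variables, and its coefficients must be Dulac maps of these variables on the same domain.
\end{definition}

After shrinking the domain slightly, this class is stable under products, under composition in $x$, and under differentiation. The expansions may be differentiated term by term, by Cauchy's estimates and interpolation.

The fixed point of a Dulac map which uniformly contracts a ball into a smaller one is again a Dulac map. Indeed it is bounded and holomorphic. By Taylor's formula, each coefficient of its expansion in $\ell_i$ is obtained from the previous ones by solving a fixed point problem of the same type with $k-1$ lengths, and we conclude by induction on $k$.

\begin{theorem}\label{omin}
Let finitely many scalar Dulac functions of finitely many variables be given. Restrict each of them to the product of a compact real cube in $B$ with $[c+3,\infty)^k$. These restrictions and the exponential are definable in one o-minimal structure.
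\end{theorem}

The proof is in Appendix \ref{appomin}. We use only the basic properties of such structures \cite{vdD}: definable choice, the monotonicity theorem with bounds uniform in families, and the finiteness of the set of critical values of a definable $C^1$ function.

On an annulus, the substitution $U=|x|^{-1}v(t,x/|x|)$, $t=t_0-\log|x|$, turns $\Delta U+U^3=0$ into $v_{tt}-A^2v+v^3=0$, where $A=(1-\Delta_{S^3})^{1/2}$ has spectrum $\{1,2,\dots\}$. With $v^\pm=\frac12(v\pm A^{-1}v_t)$ this reads
\begin{equation}\label{neck}
v^-_t=-Av^-+\tfrac12A^{-1}v^3,\qquad v^+_t=Av^+-\tfrac12A^{-1}v^3,\qquad v=v^-+v^+ .
\end{equation}

\begin{lemma}[Necks]\label{lemneck}
For data $v^-(0),v^+(\ell)$ in a small ball of $H^{5/2}(S^3)$, the system \eqref{neck} has a unique small solution on $[0,\ell]$, and this solution is $O(e^{-t}+e^{t-\ell})$. The map
$$(v^-(0),v^+(\ell),\ell)\mapsto(v^+(0),v^-(\ell))$$
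is a Dulac map. Up to $O(e^{-\re\ell/2})$, it is given by the decaying solutions on two half cylinders.
\end{lemma}

The proof is in Appendix \ref{appneck}.

\subsection{Construction of the approximate profiles}

\begin{lemma}[Approximate profiles]\label{profiles}
Given $K$, there are finitely many smooth families $U(\xi)$, bounded in $\dot H^1$ and uniformly $O(|x|^{-2})$ at infinity, with the following properties. The parameter $\xi$ ranges in the product of a compact cube with $[\ell_0,\infty)^k$; the last $k$ coordinates are called lengths. We set $\varpi_i=e^{-\xi_i/4}$ if $\xi_i$ is a length, and $\varpi_i=1$ otherwise.

\emph{(1)} $\Delta U+U^3=\sum c_j\psi_j$ with $c_j(\xi)\in\R$ and $\psi_j(\xi)\in C_c^\infty$. The functions $F(\xi)=E(U)$ and $m(\xi)=\int U^3$ are Dulac functions, and Theorem \ref{omin} applies to them on a neighbourhood of the parameter set.

\emph{(2)} If $V$ satisfies \eqref{classB} and $E'(V)$ is small in $\dot H^{-1}$, then for one of the families
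\begin{equation}\label{capture}
V=U(\xi)+\phi,\qquad\int\phi\psi_j=0,\qquad\|\phi\|_{\dot H^1}\leq C\|E'(V)\|_{\dot H^{-1}}.
\end{equation}

\emph{(3)} For each $i$ there is a vector field $\cX$, supported in a fixed ball, with $|\cX|\lesssim\varpi_i$ and $|\nabla\cX|\lesssim1$, such that $\pa_{\xi_i}\psi_j+\operatorname{div}(\cX\psi_j)$ is a multiple of $\psi_j$. The function $Z=\pa_{\xi_i}U+\cX\cdot\nabla U$ satisfies
$$\|Z\|_{\dot H^1}+\|Z\|_{L^{8/3}}\lesssim1,\qquad\|Z\|_{L^2(B_R)}\lesssim\varpi_i\sqrt{\log R}\quad(R\geq2).$$
\end{lemma}

\begin{proof}
\step{1}{Trees}
Let $V_n$ satisfy \eqref{classB} with $E'(V_n)\to0$. By Struwe's theorem \cite{St,Ge}, a subsequence is, up to $o(1)$ in $\dot H^1$, a finite sum of steady states in pairwise orthogonal frames $(x_n^i,\lambda_n^i)$. Since $\int Q^4>2$, the centers and scales are bounded.

Add the frame $(0,1)$ and the frames $(x_n^i,|x_n^i-x_n^j|+\lambda_n^i+\lambda_n^j)$, and keep one frame in each class of equivalent ones. Ordered by asymptotic inclusion, these frames form a tree with root $(0,1)$. If $\alpha'$ is a child of $\alpha$, then
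$$\lambda_{\alpha'}/\lambda_\alpha\to0,\qquad(x_{\alpha'}-x_\alpha)/\lambda_\alpha\to z^0_{\alpha'},$$
and distinct children have distinct limit points. Let $W_\alpha$ be the weak limit of $V_n$ in the frame $\alpha$. It is a steady state, possibly zero. We call $(W_\alpha,z^0_{\alpha'})$ the limit tree.

\step{2}{The family attached to a tree}
For each $\alpha$, the kernel of $\Delta+3W_\alpha^2$ in $\dot H^1$ has finite dimension $d$. Choose $\Psi_j\in C_c^\infty$, dual to a basis of this kernel and vanishing near the points $z^0_{\alpha'}$. Then
\begin{equation}\label{border}
(\phi,c)\mapsto\Big(\Delta\phi+3W_\alpha^2\phi-\sum c_j\Psi_j,\ \Big(\int\phi\Psi_j\Big)_j\Big)
\end{equation}
is an isomorphism from $\dot H^1\times\R^d$ to $\dot H^{-1}\times\R^d$.

Fix a small $\varrho$. The parameters are $\xi=(a,z,\ell)$, with $a_j$ close to $\int W_\alpha\Psi_j$, $z$ close to $z^0$, and one large length $\ell_{\alpha'}$ for each vertex other than the root. They define frames by
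$$x_{\alpha'}=x_\alpha+\lambda_\alpha z_{\alpha'},\qquad\lambda_{\alpha'}=\varrho^2e^{-\ell_{\alpha'}}\lambda_\alpha ,$$
and we set $\psi_j=\lambda_\alpha^{-3}\Psi_j((x-x_\alpha)/\lambda_\alpha)$. We solve
\begin{equation}\label{eqU}
\Delta U+U^3=\sum c_j\psi_j,\qquad\int U\psi_j=a_j .
\end{equation}

The space is divided into bodies, necks and an exterior region. The body $\alpha$ is $B_{1/\varrho}\setminus\bigcup B(z_{\alpha'},\varrho)$ in its own frame. The necks are annuli of lengths $\ell_{\alpha'}$, and the exterior region is a half cylinder. We pull each body back to a fixed domain by a diffeomorphism which is affine in $z$ and is a translation near each hole.

The unknowns are the $c_j$ and the restrictions of $U$ to the bodies, in $H^3$. On each boundary sphere, one of the components $v^\pm$ of the Cauchy data is a datum for the adjacent neck, and it is $O(\varrho)$. We require the other component to take the value given by Lemma \ref{lemneck}. This is a system of Dulac equations.

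For $\ell=\infty$ the bodies decouple and $(W_\alpha,0)$ is a solution. The linearized system is a compact perturbation of the one with zero potential, which is Poisson's equation on $\R^4$ with sources in the body and on its boundary. So it is Fredholm of index zero. An element of its kernel extends to the half cylinders as an element of the kernel of \eqref{border}, and therefore vanishes. The contraction principle now gives a locally unique solution, which is a Dulac map of $\xi$.

The contributions of the bodies and of the exterior region to $F$ and $m$ are Dulac functions. On a neck, $\int U^3=-\int\Delta U$ is a boundary term. The derivative of the energy of a neck with respect to its data is also a boundary term, and we integrate it along the segment from zero to the data. This proves (1).

\step{3}{Decomposition}
Let $V_n$ be as in Step 1, with a limit tree $(W_\alpha',z'_{\alpha'})$ close to the one used in Step 2. Its frames define $z_n$ and $\ell_n$, and we put $a_{n,j}=\int V_n\psi_j$. By local uniqueness, the solution of Step 2 at the limit parameters is $(W'_\alpha,0)$. Hence $\phi_n=V_n-U(\xi_n)\to0$ in $L^4$, and
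$$\Delta\phi_n+(V_n^2+V_nU+U^2)\phi_n=-E'(V_n)-\sum c_j\psi_j,\qquad\int\phi_n\psi_j=0.$$
Suppose that $\|E'(V_n)\|_{\dot H^{-1}}=o(\|\phi_n\|_{\dot H^1}+|c|)$, and normalize the quantity in parentheses to $1$. In each frame the weak limit of $(\phi_n,c)$ vanishes, since \eqref{border} is still invertible for $W'_\alpha$. Then the potential term tends to zero in $L^{4/3}$, so $\|\phi_n\|_{\dot H^1}+|c|\to0$, a contradiction. Thus \eqref{capture} holds along a subsequence.

The space of limit trees is a separable metric space, so countably many families suffice for all such sequences. Enumerate them. If (2) failed, there would be $V_n$ with $E'(V_n)\to0$ for which \eqref{capture}, with $C=n$, fails for each of the first $n$ families. This contradicts what we have just shown.

\step{4}{Variations}
For $\xi_i=a_j$ take $\cX=0$. For a component of $z_{\alpha'}$, take the velocity of the corresponding translation, cut off inside the body $\alpha$ near the hole of $\alpha'$. In both cases the bounds follow from Cauchy's estimates on each piece.

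For $\xi_i=\ell=\ell_{\alpha'}$ take
$$\cX=-(x-x_{\alpha'})\,\chi\big(\varrho(x-x_{\alpha'})/\lambda_{\alpha'}\big).$$
In their own frames, all pieces except the neck of $\alpha'$ have an $\ell$ derivative of size $O(e^{-\ell/2})$. On that neck, $\omega=|x-x_{\alpha'}|\pa_\ell U$ solves $\omega_{tt}-A^2\omega+3v^2\omega=0$. It is $O(e^{-\ell/2})$ at $t=0$ and $O(1)$ at $t=\ell$, so $|\omega|\lesssim e^{(t-\ell)/2}$ by the maximum principle. Thus $Z$ is bounded in $\dot H^1$, is $O(e^{-\ell/4})$ in $L^4$ outside a ball of radius $O(e^{-\ell/2})$, and is $O(e^{-\ell/2}|x|^{-2})$ at infinity. This gives (3).
\end{proof}

\subsection{Proof of Proposition \ref{static}}
We drop the index $n$, and assume $\e\geq0$ by the symmetry $(V,\e)\mapsto(-V,-\e)$.

\step{1}{Reduction to finite dimension}
We have $\|E'(V)\|_{\dot H^{-1}}\lesssim\eta$. So $V=U(\xi)+\phi$ for a fixed family, with $\|\phi\|_{\dot H^1}\lesssim\eta$. Since $E'(U)\phi=0$,
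\begin{equation}\label{values}
E(V)=F(\xi)+O(\eta^2),\qquad\int V^3=m(\xi)+O\big(\eta(1+\|V\|_{L^2})\big).
\end{equation}
Moreover $U\to W$ in $L^3$, by Rellich's theorem and the decay of $U$. This proves (a).

With $\cX$ and $Z$ as in Lemma \ref{profiles}, set
$$\mathcal Q(v)=E'(v)[Z-\cX\cdot\nabla v],\qquad\mathcal Q_1(v)=3\int v^2Z+\int v^3\operatorname{div}\cX .$$
After an integration by parts, $\mathcal Q$ involves $\cX$ only through $\nabla\cX$, so it is a uniformly bounded polynomial on $\dot H^1$. We have $\mathcal Q(U)=\pa_iF$ and $\mathcal Q_1(U)=\pa_im$. Differentiating the equation of $U$ gives
$$\mathcal Q'(U)\phi=-\sum\pa_ic_j\int\psi_j\phi-\sum c_j\int\big(\pa_i\psi_j+\operatorname{div}(\cX\psi_j)\big)\phi=0.$$
Also $\e|\mathcal Q_1(V)-\mathcal Q_1(U)|\lesssim\e\eta(1+\|V\|_{L^2})\leq\eta^2$. Therefore
$$\pa_i(F-\e m)=\mathcal Q(V)-\e\mathcal Q_1(V)+O(\eta^2)=-\int f\,(Z-\cX\cdot\nabla V)+O(\eta^2).$$
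The function $G=F-E_*-\e m$ thus satisfies
\begin{equation}\label{grad}
G\to0,\qquad|\pa_iG|\leq\delta\big(CL^{2/3}\varpi_i+o(1)\big).
\end{equation}
Since $F$ and $m$ are Dulac functions, we also have
\begin{equation}\label{longneck}
|\pa_iF|+|\pa_im|\lesssim\varpi_i^2 .
\end{equation}

In particular $\nabla F(\xi_n)\to0$. So $E_*$ is a critical value of $F$, or of one of its limits as some of the lengths tend to infinity. By Theorem \ref{omin}, only finitely many values of $E_*$ are possible, and we may fix one of them.

\step{2}{Integration along a definable curve}
Suppose that the conclusion of (c) fails for some $\kappa\in(0,1)$. By \eqref{values}, along a subsequence,
\begin{equation}\label{fail}
|\e m|\lesssim\delta\lesssim|G|+|\e m|,\qquad\log\e/\log\delta\to\kappa .
\end{equation}
Bound all the quantities which tend to zero in \eqref{grad} and \eqref{fail} by one auxiliary parameter. Definable choice then gives a definable curve $L\mapsto(\xi,\e)$, $L\to\infty$, along which the same relations hold with $\delta=e^{-L}$.

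Along this curve $\varpi_i\,d\xi_i/dL$ is definable and integrable, hence $O(1/L)$. If $\xi_i=O(L)$, then $d\xi_i/dL$ is bounded, and \eqref{grad} gives $\pa_iG\,d\xi_i/dL=o(\delta)$. If $\xi_i/L\to\infty$, the same follows from \eqref{longneck}. Finally $d\log\e/dL\to-\kappa$ by l'H\^opital's rule. Hence
$$\frac{dG}{dL}=\kappa\,\e m+o(\delta).$$
The ratio $\e m/\delta$ has a finite limit, so integration yields $G=-\kappa\,\e m+o(\delta)$. With \eqref{fail} we get
\begin{equation}\label{Gdelta}
|G|\asymp\delta\quad\mbox{along the curve}.
\end{equation}

Under the assumption of (b), the function $F-E_*$ itself satisfies \eqref{grad}, by \eqref{longneck}. If $|F-E_*|\gtrsim\delta$ along a subsequence, the same argument gives a curve on which $|F-E_*|\gtrsim\delta$, $F\to E_*$ and $dF/dL=o(\delta)$. This is absurd, and (b) follows.

\step{3}{Only finitely many exponents fail}
For small $\e,\theta>0$, let $\mathcal Z_{\e,\theta}$ be the set of $\xi$ such that
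$$\e^3\leq|G|\leq\e,\qquad|\pa_iG|\leq|G|\big(|\log\e|^{3/4}\varpi_i+\theta\big)\quad\mbox{for all }i,$$
and let $I_{\e,\theta}\subset[1,3]$ be its image under $\log|G|/\log\e$. These are definable families. So there is $N$, independent of $\e$ and $\theta$, such that $I_{\e,\theta}$ consists of at most $N$ points and intervals. We may arrange that over each interval there is a $C^1$ section with values in $\mathcal Z_{\e,\theta}$, whose coordinates are monotone and whose lengths do not cross $12|\log\e|$.

For a length above this value, \eqref{longneck} gives $|\pa_iG|\lesssim|G|\varpi_i$. Hence the variation of $\log|G|$ along the section is $O(|\log\e|^{3/4}+\theta|\log\e|)$, and each interval has length $O(|\log\e|^{-1/4}+\theta)$.

Now let the conclusion of (c) fail for $\kappa$. Then $\kappa\geq\frac12$, because $\e=o(\sqrt\delta)$. By \eqref{grad} and \eqref{Gdelta}, for each fixed $\theta$ the distance from $1/\kappa$ to $I_{\e,\theta}$ tends to zero as $\e\to0$. So there are at most $N$ such $\kappa$. Collecting them over the families and the values of $E_*$ defines $\Sigma$. \qed

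\section{Decomposition of the solution}\label{secdec}

From now on $u$ is as in Theorem \ref{main}. For $0<t<T$ it is smooth and bounded with its derivatives, and $\|u(t)\|_{L^\infty}$ is unbounded as $t\to T$. The energy identity gives $\int^T\|\pa_tu\|_{L^2}^2<\infty$, and this quantity is scale invariant. Consequently, if $t_n\to T$ and $\lambda_n\to0$, the rescaled solutions $\lambda_nu(t_n+\lambda_n^2t,x_n+\lambda_nx)$ have time derivatives tending to zero in $L^2_{loc}(t\leq0)$, and
\begin{equation}\label{steady}
\mbox{every weak limit of }\lambda_nu(t_n,x_n+\lambda_n\,\cdot)\mbox{ is a steady state.}
\end{equation}

\subsection{Self similar variables and singular points}
For $t<t_1\leq T$, the energy of \cite{GK},
$$\Theta_{t_1,x_1}(t)=\int\Big(\frac{|\nabla u|^2}2+\frac{u^2}{4(t_1-t)}-\frac{u^4}4\Big)e^{-\frac{|x-x_1|^2}{4(t_1-t)}}dx,$$
is nonincreasing in $t$. We translate the point under study to the origin and set
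$$s=-\log(T-t),\qquad y=e^{s/2}x,\qquad w(s,y)=e^{-s/2}u(t,x),\qquad\mu(s)=e^{s/2}\lambda(t).$$
Then $w_s=\cL w+w^3$, and $\mathcal E(s)=\Theta_{T,0}(t)$ satisfies $\mathcal E'=-\|w_s\|^2$. Let $E_*$ be its limit.

\begin{lemma}[Virial identities]\label{lemvir}
Let $v$ be smooth with polynomially bounded derivatives, let $b\in\R$, and let $g=\cL v+v^3+3bv^2$. Then
\begin{align}
\int|y|^2(v^4+3bv^3)\rho&=\||y|\nabla v\|^2-4\|v\|^2+\||y|v\|^2+\la g,|y|^2v\ra,\label{nehari}\\
\||y|\nabla v\|^2&=-8b\int v^3\rho+b\int|y|^2v^3\rho+\la g,|y|^2v-8\Lambda v\ra.\label{virial}
\end{align}
\end{lemma}

\begin{proof}
Testing the equation with $|y|^2v$ gives \eqref{nehari}. Let
\begin{equation}\label{density}
\mathbf e=\tfrac12|\nabla v|^2+\tfrac14v^2-\tfrac14v^4-bv^3 .
\end{equation}
Testing with $\Lambda v$ gives $\frac12\|v\|^2-b\int v^3\rho-\frac12\int|y|^2\mathbf e\rho=\la g,\Lambda v\ra$. Eliminating $\int|y|^2v^4\rho$ gives \eqref{virial}.
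\end{proof}

\begin{lemma}[Singular points]\label{lemsing}
The singular set is finite and nonempty, $u$ is bounded away from it, and $E_*\geq E(Q)$ at a singular point. As $s\to\infty$,
\begin{equation}\label{wzero}
\|w(s)\|\to0,\qquad\int_{s-1}^s\||y|\nabla w\|^2\to0 .
\end{equation}
For each $A$, we have $|x||u(t,x)|\to0$ as $x\to0$, uniformly for $T-t\leq A|x|^2$.
\end{lemma}

\begin{proof}
Suppose that $t_n\to T$, $d_n\to0$ and $d_n|u(t_n,x_n)|\to\infty$. The usual doubling argument in the backward cylinder of radius $d_n$ gives points $(t_n',x_n')$ and scales $\lambda_n=o(d_n)$ at which the rescaled solutions converge locally smoothly to a nonzero limit. By \eqref{steady} it is a steady state. Evaluating $\Theta_{t_n',x_n'}$ at time $t_n'-R\lambda_n^2$ with $R$ large, and using monotonicity, we find
\begin{equation}\label{lower}
\Theta_{t_n',x_n'}(t)\geq E(Q)-o(1)\qquad\mbox{for all }t\leq t_n'-d_n^2 .
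\end{equation}
For fixed $t$ this excludes $|x_n|\to\infty$, and it shows that $\Theta_{T,x_0}(t)\geq E(Q)$ at a singular point. Letting $t\to T$, we see that there are at most $CK^2$ such points.

The identity \eqref{virial} with $v=w$ and $b=0$ gives $\||y|\nabla w\|^2\lesssim\|w_s\|$. This yields the second limit in \eqref{wzero}. Along times where $\||y|\nabla w\|\to0$ we have $w\rightharpoonup0$ in $\dot H^1$, hence $\|w\|\to0$. This extends to all times since $\int\|w_s\|^2<\infty$.

Finally, suppose that $x_n\to0$, $T-t_n\leq A|x_n|^2$ and $|x_n||u(t_n,x_n)|\to\infty$. Take $d_n=o(|x_n|)$ above, and fix a small $\theta$. By \eqref{wzero} there are times $t$ with $\theta|x_n|^2\leq t_n'-t\leq2\theta|x_n|^2$ at which $\||y|\nabla w\|\to0$. At these times $\Theta_{t_n',x_n'}(t)\leq CK^2e^{-c/\theta}+o(1)$, which contradicts \eqref{lower}. So $|x||u|$ is bounded in each region $T-t\leq A|x|^2$. The functions $ru(T+r^2t,rx)$ are then locally bounded for $x\neq0$, up to $t=0$. As $r\to0$ they tend to zero in $L^2_{loc}$, by \eqref{wzero} and the finiteness of the dissipation. By parabolic regularity the convergence is locally uniform.
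\end{proof}

In particular $u(t)$ converges smoothly away from the singular set, and weakly in $\dot H^1$, to some $u^*$. From now on the origin is a singular point.

\subsection{Equation of the concentrating part}
Fix an integer $J\geq0$, and let $\Pi$ be the orthogonal projection onto the polynomials of degree at most $J$. We decompose
$$w=p+v,\qquad p=\Pi w,\qquad b(s)=p(s,0),\qquad M(s)=\int v^3\rho .$$
We write $|p|$ for any norm of $p$; it tends to zero. Our main quantities are
$$X=\||y|\nabla v\|,\qquad D=\|v_s\|^2,\qquad Y=X+\sqrt D,\qquad N(s)^2=\int_{s-1}^sY^2,$$
$$g=\cL v+v^3+3bv^2,\qquad H=\int\mathbf e\rho-E_*,$$
with $\mathbf e$ given by \eqref{density}. Then $N\to0$, $H\to0$, and
\begin{equation}\label{Hprime}
H'=-\la g,v_s\ra-b_sM .
\end{equation}
With $h=\Pi(w^3-p^3)$, the equations are
\begin{equation}\label{eqp}
p_s=\cL p+\Pi p^3+h,\qquad g-v_s=h-(1-\Pi)p^3-3(p-b)v^2-3p^2v .
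\end{equation}
We put $q=0$ if $J=0$, and $q=\|(1-\Pi)p^3\|+|p|^J$ if $J\geq1$.

\begin{lemma}[Modulation estimates]
For large $s$,
\begin{gather}
\|(1+|y|^2)v\|+\mu+|M|+|h|\lesssim X,\qquad\|v\|\lesssim N,\label{rough}\\
|M|\lesssim\frac{Y+q}{\sqrt{|\log\|v\||}},\qquad\|g-v_s\|\leq o(Y)+Cq,\label{Mbound}\\
\int|y|^2(v^4+|v|^3)\rho+|bM|\lesssim X^2+\|g\|^2,\qquad X^2\leq-16bM+C\|g\|^2 .\label{coercive}
\end{gather}
\end{lemma}

\begin{proof}
Integrating $v^2\operatorname{div}(y\rho)$ and $v^2\operatorname{div}(y|y|^2\rho)$ by parts gives $\|(1+|y|^2)v\|\lesssim X+\||y|v\|$. Since $\la v,1\ra=0$, the last term is removed by compactness. Sobolev's inequality then gives $\||y|v\rho^{1/2}\|_{L^4}\lesssim X$, whence $\mu\lesssim X$. The bound $\|v\|\lesssim N$ follows by integration in time.

For every $\theta>0$, the function $v\rho^\theta$ is bounded in $L^4$. So H\"older's inequality gives, for every $j$,
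\begin{equation}\label{cubic}
\int|y|(1+|y|)^j|v|^3\rho\lesssim X\,\|(1+|y|)^jv\rho^{3/8}\|_{L^2}\lesssim X\|v\|^{1/2}.
\end{equation}
Also $\int_{B_1}|v|^3\lesssim\|v\|$. Hence $|M|\lesssim X$ and $|h|\leq C|M|+o(X)$, which completes \eqref{rough}.

For $J\geq1$, we split the last two terms of \eqref{eqp} at $|y|=|p|^{-1/(4J)}$. The inner part has norm $O(|p|^{1/2}X)$, and the outer part is smaller than any power of $|p|$. So for all $J$,
\begin{equation}\label{gvs}
\|g-v_s\|\leq C|M|+o(X)+Cq .
\end{equation}

Let $l=\frac14|\log\|v\||$ and $\varphi=\Phi(l^{-1}\log(1/|y|))$, where $\Phi$ is smooth, equal to $0$ on $\R_-$ and to $1$ on $[1,\infty)$. Then $\|\varphi\|+\|\cL\varphi\|\lesssim l^{-1/2}$. By \eqref{cubic}, $|M-\la v^3,\varphi\ra|\lesssim X\|v\|^{1/4}$. Testing the definition of $g$ with $\varphi$ gives $|M|\lesssim l^{-1/2}(X+\|g\|)$. Together with \eqref{gvs}, this proves \eqref{Mbound}.

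Finally $\int|y|^2|v|^3\rho\lesssim X(\int|y|^2v^4\rho)^{1/2}$, and \eqref{coercive} follows from Lemma \ref{lemvir}.
\end{proof}

The next lemma controls the scale at every time by a time average.

\begin{lemma}[Control of the scale]\label{lemscale}
There is $C$ such that, for large $s$,
$$\mu(s)\leq CN(s),\qquad\int_{|y|<CN(s)}|\nabla w|^2\geq E_* .$$
\end{lemma}

\begin{proof}
Let $s_n\to\infty$ and $N(s_n)\ll R_n\ll1$. It suffices to show that along a subsequence, at time $s_n$,
$$\int_{|y|>R_n}w^4\rho\to0,\qquad\liminf\int_{|y|<R_n}|\nabla w|^2\geq2E_* .$$
Take a profile decomposition \cite{Ge} of $w(s_n)$, with remainder small in $L^4$. By \eqref{wzero}, a profile on which $\rho$ does not tend to zero has vanishing scale. By \eqref{steady} it is a steady state, so there are finitely many such profiles. Choose $N(s_n)\ll r_n\ll R_n$, with $r_n$ not comparable to any of their scales, and let $\psi=1-\chi(y/r_n)$.

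In the frame of each profile, $\psi\rho$ tends to a constant almost everywhere. Since $\int|\nabla W|^2=\int W^4$ for steady states, the orthogonality of the profiles gives
$$\int\psi\,\mathbf e\rho\geq\frac14\int\psi w^4\rho-o(1)\qquad\mbox{at time }s_n.$$
On the other hand $X\leq N(s_n)$ at some time of $[s_n-1,s_n]$, and there $\int\psi\,\mathbf e\rho\leq o(1)$. Moreover
$$\frac d{ds}\int\psi\,\mathbf e\rho=-\la\psi g+\nabla\psi\cdot\nabla v,v_s\ra-b_s\int\psi v^3\rho ,$$
and the integral of the absolute value of the right side over this interval is at most $CN(s_n)/r_n+o(1)$. So $\int\psi\,\mathbf e\rho\leq o(1)$ at time $s_n$. Both claims follow, since $\int\mathbf e\rho\to E_*$.
\end{proof}

\subsection{The energy inequality}
Let $\Sigma$ be given by Proposition \ref{static} for the bound $C_0K$, where $C_0$ is a large universal constant.

\begin{proposition}\label{key}
Let $s_n\to\infty$, and evaluate all quantities at time $s_n$. Let $Y+q\leq Y_n\to0$, $\delta_n=Y_n^2$ and $L_n=|\log\delta_n|$. Let $\mu_n\geq\mu(s_n)$ satisfy $Y_n^C\leq\mu_n\leq CY_n$ for some $C$.

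\emph{(a)} If $\mu_nw(s_n,\mu_n\,\cdot)\rightharpoonup W$, then $M=\mu_n\big(\int W^3+o(1)\big)+O(\delta_nL_n)$.

\emph{(b)} If $|b|\mu_n\lesssim\delta_nL_n^{2/3}$, then
\begin{equation}\label{loja}
H+bM\leq\frac{\|g\|^2}{J+2}+o(\delta_n).
\end{equation}

\emph{(c)} If $\log(|b|\mu_n)/\log\delta_n\to\kappa\in(0,1)\setminus\Sigma$, then \eqref{loja} holds and $bM=o(\delta_n)$.
\end{proposition}

By \eqref{rough}, the choice $\mu_n=CY_n$ is always allowed.

\begin{proof}
\step{1}{The outer region}
Let $v_\infty$ and $g_\infty$ be weak limits of $v/Y_n$ and $g/Y_n$ in $L^2(\rho)$. By \eqref{Mbound} and \eqref{cubic}, $(v^3+3bv^2)/Y_n\to0$ as distributions on all of $\R^4$. So $\cL v_\infty=g_\infty$, including at the origin, and $v_\infty\in H^1(\rho)$. Since $\Pi v_\infty=0$,
\begin{equation}\label{gap}
\tfrac12\la-\cL v_\infty,v_\infty\ra\leq\frac{\|g_\infty\|^2}{J+2}.
\end{equation}
On compact subsets of $\R^4\setminus\{0\}$, $v$ is $O(Y_n)$ in $L^4$. By elliptic regularity, $v/Y_n$ is bounded in $L^6$ there and converges in $H^1$. At infinity we use $\int|y|^2|\mathbf e|\rho\lesssim\delta_n$, which follows from \eqref{coercive}. Hence, if $r_n\to0$ slowly enough,
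\begin{equation}\label{outer}
\frac1{\delta_n}\int_{|y|>r_n}\mathbf e\rho\to\tfrac12\la-\cL v_\infty,v_\infty\ra,\qquad\int_{r_n<|y|<2r_n}\Big(|\nabla v|^2+\frac{v^2}{r_n^2}+v^6\Big)=o(\delta_n).
\end{equation}
We also require $r_n\geq L_n^{-1/6}$ and $b=o(r_n^2)$.

\step{2}{The inner region}
Let $\tilde V=\chi(y/r_n)v$ and $\tilde f=\Delta\tilde V+\tilde V^3+3b\tilde V^2$. Up to terms supported in the annulus, $\tilde f$ equals $\chi(y/r_n)(g+\frac12\Lambda v)$. Thus
$$\|\tilde f\|_{L^2}=o(Y_n/r_n),\qquad\|\tilde f\|_{\dot H^{-1}}\lesssim r_n\|\tilde f\|_{L^2}=o(Y_n).$$
By \eqref{coercive},
\begin{equation}\label{Mcut}
M=\int\tilde V^3+O(\delta_n/r_n^2).
\end{equation}
Testing the equation of $\tilde V$ with $|y|^2\tilde V$ gives
$$\int|y|^2\tilde V^4=\int|y|^2|\nabla\tilde V|^2-4\int\tilde V^2+o(\delta_n).$$
We insert this and $\rho=1-\frac14|y|^2+O(|y|^4)$ in the energy. The terms $\int\tilde V^2$ cancel, and we obtain
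\begin{equation}\label{inner}
\int_{|y|<r_n}\mathbf e\rho=E(\tilde V)-bM-\frac1{16}\int|y|^2|\nabla\tilde V|^2+o(\delta_n).
\end{equation}
In particular $E(\tilde V)\to E_*$.

\step{3}{Conclusion}
Set $V_n(x)=\mu_n\tilde V(\mu_nx)$ and $\e_n=b\mu_n$. Then \eqref{classB} holds with $C_0K$, because $\mu_n\geq\mu(s_n)$. Moreover
$$\|f_n\|_{L^2}=\mu_n\|\tilde f\|_{L^2}\lesssim\delta_nL_n^{1/6},\qquad\eta_n\lesssim\|\tilde f\|_{\dot H^{-1}}+|b|Y_n=o(Y_n),$$
and $\e_n\int V_n^3=bM+o(\delta_n)=O(\delta_n)$. So Proposition \ref{static} applies. Its part (a) and \eqref{Mcut} give (a). Its parts (b) and (c), with \eqref{gap}, \eqref{outer} and \eqref{inner}, give (b) and (c).
\end{proof}

\section{Lyapounov monotonicity}\label{seclyap}

In this section $J=0$. Then $p=b$ is constant in space and $q=0$.

\begin{proposition}[Decay at the fundamental rate]\label{decay}
The function $e^{s/2}b$ has a finite limit, and
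$$\int^\infty e^sY^2\,ds<\infty,\qquad N(s)^2\lesssim\frac{e^{-s}}s .$$
\end{proposition}

\begin{proof}
\step{1}{The Lyapounov functional}
Let $R=b^2|\log|b||^{-4/3}$. We apply Proposition \ref{key}(b) along arbitrary sequences, with $Y_n=Y+\sqrt R$ and $\mu_n=CY_n$. This gives
\begin{equation}\label{lojazero}
H+bM\leq\tfrac12D+o(Y^2+R).
\end{equation}
Along sequences where $Y$ stays away from zero, this inequality is trivial.

Let $\omega=\int\rho$ and $r=b_s+\frac12b$. By \eqref{eqp}, $\omega r=M+\omega b^3+3b\|v\|^2$. Next,
$$\mathcal E-E_*=H+\tfrac\omega4b^2+O(b^4)+o(X^2),\qquad-\mathcal E'=D+\omega b_s^2\geq D+\tfrac\omega4b^2-\omega br .$$
Hence, by \eqref{lojazero},
$$\mathcal E'+\mathcal E-E_*\leq-D+H+bM+o(Y^2+R)\leq-\tfrac12D+o(Y^2+R).$$
By \eqref{coercive} we also have
$$(\omega b^2)'+\omega b^2=2\omega br\leq-\tfrac18X^2+CD+o(Y^2+R).$$
Let $\mathcal F=\mathcal E-E_*+\theta\omega b^2$ with $\theta>0$ small. Since $\mathcal E\geq E_*$, we have $b^2\lesssim\mathcal F\to0$, and
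$$\mathcal F'+\mathcal F+cY^2\leq C\mathcal F|\log\mathcal F|^{-4/3}.$$
This first gives $\mathcal F\lesssim e^{-s/2}$, so the right side is $O(s^{-4/3}\mathcal F)$. Hence $e^s\mathcal F$ is bounded and $e^sY^2$ is integrable. Since $|br|\lesssim Y^2+b^4$, the function $e^sb^2$ converges, and so does the continuous function $e^{s/2}b$.

\step{2}{The logarithmic gain}
Now $|b|+\|v\|\lesssim e^{-s/2}$, so \eqref{Mbound} gives $|bM|\lesssim e^{-s/2}s^{-1/2}Y$. By \eqref{coercive}, $Y^2\lesssim D+e^{-s}/s$. Since $|b_s|\lesssim|b|+X$, the relations \eqref{Hprime} and \eqref{lojazero} become
$$H'\leq-\tfrac9{10}D+C\frac{e^{-s}}s,\qquad H\leq\tfrac35D+C\frac{e^{-s}}s .$$
Thus $H'\leq-\frac32H+Ce^{-s}/s$, and $H\leq Ce^{-s}/s$. Integrating the first inequality from $s$ to infinity gives $\int_s^\infty D\lesssim e^{-s}/s$, and the bound on $N$ follows.
\end{proof}

\subsection*{Proof of Theorem \ref{main}, (i) and (ii)}

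\step{1}{The speed}
The bound on $\lambda$ follows from Lemma \ref{lemscale} and Proposition \ref{decay}. Let $A=\|u(t)\|_{L^\infty}$. By the local theory, $t'=t+cA^{-2}<T$ and $\|\nabla u(t')\|_{L^\infty}\lesssim A^2$. The second bound of Lemma \ref{lemscale}, at time $t'$, gives
$$E_*\lesssim A^4(T-t)^4|\log(T-t)|^{-2}.$$
This proves \eqref{speed}.

\step{2}{The time derivative outside the parabola}
Let $\psi=(1-\chi(16y))\chi(x/r_0)$. By Lemma \ref{lemsing}, $3u^2\leq\frac12|x|^{-2}$ on its support if $r_0$ is small. We multiply $(\pa_t-\Delta-3u^2)u_t=0$ by $\psi^2u_t$ and use Hardy's inequality $\int|\nabla f|^2\geq\int f^2/|x|^2$:
$$\frac d{dt}\int\psi^2u_t^2+\int\psi^2\frac{u_t^2}{|x|^2}\leq C+\frac C{T-t}\int_{|x|<\sqrt{T-t}}u_t^2 .$$
Now $(T-t)^{3/2}u_t=v_s+\frac12\Lambda v+r$, and $|r|\lesssim X+|b|^3$. So the time integral of the last term is at most $C\int e^s(Y^2+b^6)ds<\infty$. Therefore
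\begin{equation}\label{ut}
\sup_t\int\psi^2u_t^2+\int^T\!\!\int\psi^2\frac{u_t^2}{|x|^2}<\infty .
\end{equation}
By interior parabolic estimates, $|x|^2u_t\to0$ as $x\to0$, uniformly for $T-t\leq4|x|^2$.

\step{3}{Regularity of $u^*$}
The function $\tilde v=e^{s/2}v$ satisfies
$$\Delta\tilde v+w^2\tilde v=(T-t)u_t-w^2e^{s/2}b .$$
On $\frac12\leq|y|\leq2$, both $w$ and the right side tend to zero uniformly, and $\tilde v\to0$ in $L^2$. So $\tilde v\to0$ uniformly on $|y|=1$, that is, $u(T-|x|^2,x)\to\lim e^{s/2}b$. By Step 2 the limit is the same for all times $t\in[T-|x|^2,T)$. Hence $u^*$ is continuous at the origin.

By \eqref{ut}, $\Delta u^*+(u^*)^3$ is square integrable in a punctured ball. The puncture is removable since $u^*\in\dot H^1$. \qed

\section{Quantization of the speed}\label{secquant}

We now prove (iii) and (iv), with
$$\mathcal N=\{1\}\cup\Big\{\frac1{2\kappa-1}:\ \kappa\in\Sigma,\ \kappa>\frac12\Big\}.$$
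Assume that $\beta<\infty$, fix $J\geq4\beta+4$, and let
$$\gamma=\sup\Big\{a:\ \int^\infty e^{2as}Y^2\,ds<\infty\Big\}.$$
The present $Y$ is bounded by a multiple of the one for $J=0$. So Proposition \ref{decay} and Lemma \ref{lemscale} give
$$|p|\lesssim e^{-s/2},\qquad\tfrac12\leq\gamma\leq\beta-\tfrac12 .$$
Below, $\gamma_-<\gamma<\gamma_1<\gamma_2$ are fixed numbers sufficiently close to $\gamma$.

\step{1}{Expansion of the regular part}
Give $\sigma=T-t$ the degree two. Every polynomial $P_0(x)$ of degree at most $J$ is the value at $\sigma=0$ of a unique polynomial $P(\sigma,x)$ of degree at most $J$ such that $P_\sigma+\Delta P+P^3$ has only terms of degree at least $J-1$. Set $p_*=e^{-s/2}P(e^{-s},e^{-s/2}y)$ and $d=p-p_*$. By \eqref{eqp} and \eqref{rough},
\begin{equation}\label{eqd}
d_s=\cL d+O\big(e^{-s}|d|+X+e^{-Js/2}\big).
\end{equation}
Suppose that $|d|\leq e^{-(\frac{j+1}2-o(1))s}$ with $\frac{j+1}2<\gamma$. Integrating \eqref{eqd} mode by mode gives
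$$d=e^{-\frac{j+1}2s}\phi+O\big(e^{-(\min(\gamma,\frac{j+2}2)-o(1))s}\big),$$
where $\phi$ is zero or an eigenfunction of degree $j$. Adding the top degree part of $\phi$ to $P_0$ removes the first term. Starting from $P_0=0$, after finitely many steps we obtain
\begin{equation}\label{expand}
|d|\lesssim e^{-\gamma_-s},\qquad q=o(e^{-\gamma_2s}),\qquad b=\sum_{k\geq1}b_ke^{-(k-\frac12)s}+d(s,0),
\end{equation}
where the sum is finite. The exponents in this sum are half integers because $P(\sigma,0)$ is a polynomial in $\sigma$.

If $\gamma=\beta-\frac12$ and $\beta$ is an integer, there is nothing to prove. Otherwise we are in one of three cases:
\begin{itemize}
\item[(A)] $b_k=0$ whenever $k-\frac12<\gamma$, and $\gamma+\frac12$ is not an integer;
\item[(B)] $b_k=0$ whenever $k-\frac12<\gamma$, and $\gamma<\beta-\frac12$;
\item[(C)] there is a smallest $k$ with $b_k\neq0$, and $k-\frac12<\gamma$.
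\end{itemize}
Set $\bar Y=Y+e^{-\gamma_2s}+\mathfrak d$, where $\mathfrak d$ is the norm of the radial part of $d$ in case (A), and $\mathfrak d=0$ in the other cases.

\step{2}{A criterion for improved decay}
We claim that the following estimates cannot both hold as $s\to\infty$:
\begin{equation}\label{star}
(|b|+|b_s|)|M|=o(\bar Y^2),\qquad H\leq\frac D{J+2}+o(\bar Y^2).
\end{equation}
Suppose that they do. By \eqref{Hprime}, \eqref{Mbound} and \eqref{coercive},
$$H'=-D+o(\bar Y^2),\qquad X^2\leq CD+o(\bar Y^2).$$
Let $\varphi=\min(e^{2\gamma_1s},Ae^{2\gamma_-s})$ with $A$ large. All the integrals below converge. Also $\varphi H\to0$, because $|H(s)|\lesssim\int_s^\infty\bar Y^2$.

In case (A), the radial eigenvalues $k-\frac12$ of $-\cL$ lie outside $[\gamma_-,\gamma_2]$. So \eqref{eqd} and Young's convolution inequality give, in all cases,
$$\int_{s_0}^\infty\varphi\,\bar Y^2\leq C(s_0)+C\int_{s_0}^\infty\varphi\,Y^2,$$
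with constants independent of $A$.

We multiply the equation for $H'$ by $\varphi$ and integrate. Since $0\leq\varphi'\leq2\gamma_1\varphi$,
$$\int_{s_0}^\infty\varphi D\leq C(s_0)+\frac{2\gamma_1}{J+2}\int_{s_0}^\infty\varphi D+o_{s_0\to\infty}(1)\int_{s_0}^\infty\varphi\,\bar Y^2 .$$
Here $2\gamma_1/(J+2)\leq\frac12$. For $s_0$ large, $\int\varphi Y^2$ is therefore bounded independently of $A$. Letting $A\to\infty$ contradicts the definition of $\gamma$.

\step{3}{Verification of the criterion}
It suffices to check \eqref{star} along sequences $s_n\to\infty$ with
$$Y_n:=\bar Y(s_n)=e^{-(a+o(1))s_n}\to0,\qquad0\leq a\leq\gamma_2 .$$
Recall that $M=o(\bar Y)$. If $|b|+|b_s|\lesssim\bar Y$, then \eqref{star} follows from Proposition \ref{key}(b) with $\mu_n=CY_n$. By \eqref{eqd} and \eqref{expand} this always applies in case (A), which is therefore impossible.

In case (B), $|b|\lesssim e^{-\gamma_-s}$ and $|b_s|\lesssim e^{-\gamma_-s}+X$, so we may assume $a\geq\gamma_-$. Take $\mu_n=e^{-a's_n}$ with $a'=\frac12(\gamma+\beta-\frac12)$. This choice is allowed because $\gamma_2<a'<\beta-\frac12$, and $e^{-\gamma_-s_n}\mu_n=o(Y_n^2)$. Parts (a) and (b) of Proposition \ref{key} give \eqref{star}. So case (B) is impossible too.

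In case (C), $|b|\asymp e^{-(k-\frac12)s}$ and $|b_s|\lesssim|b|+X$, so we may assume $a\geq k-\frac12$. For an allowed choice $\mu_n=e^{-(a'+o(1))s_n}$,
\begin{equation}\label{kappa}
\frac{\log(|b|\mu_n)}{\log Y_n^2}\to\kappa=\frac{k-\frac12+a'}{2a}.
\end{equation}
If $\kappa>1$, parts (a) and (b) of Proposition \ref{key} give \eqref{star}. If $\kappa<1$ and $\kappa\notin\Sigma$, part (c) does.

When $a<\beta-\frac12$, every $a'\in(a,\beta-\frac12)$ is allowed, and we choose one with $\kappa\notin\Sigma\cup\{1\}$. There remain only the sequences with $a\geq\beta-\frac12$. Since $\gamma_2$ is close to $\gamma$, they satisfy
\begin{equation}\label{remaining}
\beta-\tfrac12=\gamma\leq a\leq\gamma_2 .
\end{equation}
For these we take $\mu_n=CY_n$. Then $\kappa$ is as close as we wish to
$$\kappa_0=\frac12+\frac{k-\frac12}{2\gamma}\in\Big(\frac12,1\Big).$$
If $\kappa_0\notin\Sigma$, then \eqref{star} holds along every sequence, which contradicts Step 2. Hence $\gamma=\beta-\frac12$ and $\kappa_0\in\Sigma$. This is \eqref{quant} with $\nu=1/(2\kappa_0-1)$.

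\step{4}{Non integer exponents}
If $\beta$ is not an integer, we are in case (C). By Step 2 there is a sequence along no subsequence of which \eqref{star} holds, and it satisfies \eqref{remaining}. If $\mu(s_n)\leq e^{-a''s_n}$ along a subsequence, for some $a''>a$, we could again choose $a'$ with $\kappa\notin\Sigma\cup\{1\}$. So $\mu(s_n)=e^{-(a+o(1))s_n}$, and $\mu_n=\mu(s_n)$ is allowed. By \eqref{coercive},
$$|M|\lesssim Y_n^2/|b|=o(\mu_n),$$
because $a>k-\frac12$. Proposition \ref{key}(a) gives $\int W^3=0$, and $W$ is a steady state by \eqref{steady}. This completes the proof of Theorem \ref{main}. \qed

\appendix

\section{Analysis of a neck}\label{appneck}

We prove Lemma \ref{lemneck}. Recall that $H^{5/2}(S^3)$ is an algebra.

\step{1}{Complex lengths}
For $\ell\in\Omega_c$, join $0$ to $\ell$ by two horizontal segments and a vertical one at $\re t=\frac12\re\ell$. Write \eqref{neck} in Duhamel form along this path, forward for $v^-$ and backward for $v^+$. We have $\|e^{-tA}\|\leq e^{-\re t}$ for $\re t\geq0$. Use the supremum norm with weight $e^{-\re t}+e^{\re(t-\ell)}$. The vertical segment contributes a factor $|\operatorname{Im}\ell|e^{-\re\ell}$ to the cubic estimate, and this is bounded on $\Omega_c$. So for small data the Duhamel map is a contraction, uniformly in $\ell$.

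If we truncate to finitely many spherical harmonics, \eqref{neck} is a holomorphic ordinary differential equation. Its small solution is then holomorphic in $\ell$ and in the data, by the implicit function theorem and uniqueness. The bounds are uniform in the truncation, so holomorphy passes to the limit. Comparing with the half cylinder solutions on each horizontal segment gives the last claim of the lemma.

\step{2}{Half cylinders}
Write \eqref{neck} as $\mathbf v_t=\mathcal A\mathbf v+\mathcal C(\mathbf v)$, with $\mathcal C$ cubic. Call \emph{end function} a continuous function on $[0,\infty)$ with an asymptotic expansion $\sum_{j\geq1}e^{-jt}P_j(t)$, where the $P_j$ are polynomials. All objects below are bounded holomorphic functions of the data in one fixed ball, and all remainders are uniform.

The spectrum of $A$ consists of integers. Splitting off finitely many modes, we see that a decaying solution of $\phi_t=\mathcal A\phi+f$ has an expansion to the same order as $f$. Each multiplication by a decaying solution improves the order by one. So, by induction on the order, the small decaying solution of \eqref{neck} is an end function. The same holds for the decaying solution of the equation linearized about it, when $\phi^-(0)$ is prescribed and the source is an end function.

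\step{3}{Expansion for real $\ell$}
Call \emph{term of order $j$} an expression
$$e^{-j\ell}\big[\phi(t)+\tilde\phi(\ell-t)+\pi(t)\big],$$
where $\phi,\tilde\phi$ are end functions, $\pi$ is a polynomial, and all three are polynomial in $\ell$.

Up to an arbitrarily high power of $e^{-\ell}$, a product $\phi(t)\tilde\phi(\ell-t)$ is a sum of terms of order at least one. Indeed, if $\phi_N$ and $\tilde\phi_N$ are long partial sums, we may replace the product by $\phi\tilde\phi_N+\phi_N\tilde\phi-\phi_N\tilde\phi_N$. In $\phi(t)e^{-j(\ell-t)}$, we subtract from $\phi$ its first $j$ terms, which leaves a term of order $j$. Finally $e^{-it}e^{-j(\ell-t)}$ has order $\min(i,j)$.

Start from the sum of the two half cylinder solutions. Its errors in the equation and in the boundary conditions have order at least one. Suppose that the errors have order at least $j$. We remove the polynomial part of order $j$ with a polynomial solution of $\pi_t-\mathcal A\pi=f$, which exists since $\mathcal A$ is invertible. We then remove the two end parts and the boundary errors of order $j$ with the linearized half cylinder problems. The new errors have order at least $j+1$.

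The Duhamel map also contracts in the unweighted supremum norm. So these approximations give the asymptotic expansion of the true solution. \qed

\section{Dulac functions are definable}\label{appomin}

We prove Theorem \ref{omin}. The notation of this appendix is independent of the rest of the paper. We use two known results.

\smallskip
\emph{Lion's theorem} \cite{L}. Let $\mathfrak F_n$, $n\geq1$, be algebras of smooth real functions on $\R^n$ which contain the affine functions. Assume that the family is stable under partial derivatives, right composition with affine maps, and inversion of nowhere vanishing elements. If every map $\R^n\to\R^n$ with components in $\mathfrak F_n$ has finitely many nondegenerate zeros, then all these functions are definable in one o-minimal structure.

\emph{Speissegger's theorem} \cite{Sp1}. An o-minimal expansion of the real field remains o-minimal when the exponential is added.

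\smallskip
Parametrize the cubes by the functions $\xi/(1+\xi^2)$ and the half lines by $\xi^2$, and consider the family generated by the resulting functions. We clear denominators and introduce the arguments of the Dulac functions as new unknowns. Theorem \ref{omin} is thus reduced to the following statement.

\begin{proposition}\label{finite}
Consider a finite system of real equations, polynomial in the unknowns and in Dulac functions of some of them. It has only finitely many isolated solutions whose arguments lie in given sets of the form (compact cube)$\,\times[c',\infty)^k$, contained in the domains of these functions.
\end{proposition}

We shall treat the orders of magnitude of a sequence of solutions one after the other. At each stage, a formal identity is turned into a true one by the Phragm\'en--Lindel\"of principle along a curve. We first describe the functions available on these curves.

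\subsection{Hardy fields on half planes}
A Hardy field is a field of real germs at $t=+\infty$ which contains $\R$ and is stable under $d/dt$. Let $p\to+\infty$ be one of its elements. A \emph{half plane of $p$} is a set $\{\re p>0,\ |p|>C\}$. A germ \emph{extends} to it if, as a function of $p$, it has a holomorphic extension. Limits on a half plane are taken as $|p|\to\infty$. We call $p$ a \emph{global coordinate} if every element of the field extends to a half plane of $p$, and the elements which tend to zero still do so there.

\begin{lemma}\label{halfplane}
Let $p$ be a global coordinate, and let $q\to+\infty$ belong to the field. If $q\ll p$, then $\re q\to+\infty$ on the half planes of $p$. If $q\gg p$, then $q$ is a global coordinate.
\end{lemma}

\begin{proof}
Let $q\ll p$ and $\kappa=d\log q/d\log p\in(0,1)$. Then
$$\log q(re^{i\vartheta})=\log q(r)+i\int_0^\vartheta\kappa(re^{i\vartheta'})\,d\vartheta' .$$
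If $\lim\kappa<1$, the claim follows. Otherwise $\epsilon=1-\kappa$ tends to zero and $\int^\infty\epsilon\,d\log p=\infty$. So the element $d\log\epsilon/d\log p$ tends to zero, on the half plane as well. Hence $\epsilon(re^{i\vartheta})\sim\epsilon(r)$ and $|\arg q|\leq\frac\pi2(1-\frac12\epsilon(r))$. This gives $\re q\gtrsim\epsilon(r)q(r)=r^{1-o(1)}$.

If $q\gg p$, we solve the differential equation $d\log p/d\log q=\kappa(p)$ along the arcs $q=re^{i\vartheta}$, $|\vartheta|\leq\frac\pi2$. The same computation shows that $|p|\asymp p(r)$ and that $p$ stays in $\{\re p>0\}$. So a half plane of $q$ is mapped holomorphically into any given half plane of $p$.
\end{proof}

We define \emph{tame fields}, each with a distinguished element called its \emph{order}, by induction. Let $\cH$ be a tame field of order $\tau$. Let $\tau_1,\dots,\tau_d\in\cH$ be positive, with $\tau_1\gg\tau$ and $\tau_j/\tau_1\to\omega_j$, where the $\omega_j$ are linearly independent over $\Q$. To start the induction, take instead for $\cH$ the field of real algebraic germs, with $\tau=\sqrt t$, $d=1$ and $\tau_1=t$.

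Put $z_j=e^{-\tau_j}$, and give $z^\alpha$, $\alpha\in\Q^d$, the \emph{weight} $\alpha\cdot\omega$. A half plane is \emph{standard} if it belongs to some $p\in\cH$ with $p/\tau_1\to1$. The tame field $\cH'$ of order $\tau_1$ is the set of real germs $\phi$ such that:
\begin{itemize}
\item for some $N$, the germ $z_1^N\phi$ extends boundedly to a standard half plane;
\item for every $N$, $\phi$ differs from an element of $\cH[z^\Q]$ by $O(z_1^N)$ on the real axis.
\end{itemize}

\begin{lemma}\label{tame}
$\cH'$ is a real closed Hardy field containing $\cH[z^\Q]$, and:

\emph{(T1)} An element which is $O(z_1^N)$ for every $N$ is zero.

\emph{(T2)} Finitely many elements extend to a common standard half plane. On a suitable one, those which tend to zero still do so, and those which tend to $+\infty$ and are $O(\tau_1)$ have real part tending to $+\infty$.

\emph{(T3)} Every positive $P\gg\tau_1$ in $\cH'$ is a global coordinate.
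\end{lemma}

\begin{proof}
By induction, or by Puiseux's theorem at the first step, every positive $p\gg\tau$ is a global coordinate of $\cH$. Let finitely many $q_i\in\cH$ tend to $+\infty$, with $q_i=c_i\tau_1+r_i$ and $r_i\ll\tau_1$. Take $p=\tau_1-r$ with $1+|r_i|\ll r\ll\tau_1$. Then $q_i-c_ip\to+\infty$ and $q_i-c_ip\ll p$. By Lemma \ref{halfplane}, $\re q_i\to+\infty$ on the half planes of $p$.

In particular, any two standard half planes contain a third one. For $c\in\cH$, the germ $ce^{-N\tau}$ is bounded on standard half planes when $N$ is large. So a monomial $cz^\alpha$ of positive weight tends to zero on one of them. Thus $\cH'$ is a ring containing $\cH[z^\Q]$.

By the Phragm\'en--Lindel\"of principle, a function which is bounded for $\re p>C$ and is $O(e^{-ap})$ on the real axis is $O(e^{-a\re p})$. This gives (T1). It also shows that an element of $\cH'$ which is $O(z_1^c)$, $c>0$, tends to zero on a standard half plane. So every nonzero element has the form $cz^\alpha(1+\psi)$, with $\psi$ of this kind. It follows that $\cH'$ is a field and that (T2) holds.

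Stability under $d/dt$ follows from Cauchy's estimates. Newton's method converges both on half planes and in weight, so $\cH'$ is henselian for the weight. Its value group is divisible and its residue field $\cH$ is real closed. Hence it is real closed.

For (T3), choose $\hat p\in\cH$ with $\tau_1\ll\hat p\ll P$. By the first part of Lemma \ref{halfplane}, every standard half plane contains a half plane of $\hat p$. So $\hat p$ is a global coordinate of $\cH'$, and the second part applies.
\end{proof}

Note one consequence. If $\ell\in\cH'$ tends to $+\infty$ and is $O(\tau_1)$, we may apply (T2) to $\ell$ and to $\ell-\sqrt\ell$. This shows that
\begin{equation}\label{inOmega}
\ell\mbox{ takes its values in }\Omega_c\mbox{ on a standard half plane.}
\end{equation}

\subsection{Proof of Proposition \ref{finite}}
Suppose that there is a sequence of distinct isolated solutions. Fix a nonprincipal ultrafilter. Real sequences modulo this ultrafilter form a real closed field $\R^*$. We write points given by sequences in bold type. A statement about them means that it holds for a set of indices in the ultrafilter.

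\step{1}{Preparation}
After translating or inverting each unknown, the sequence is an infinitesimal point $\bx\neq0$. Bounded lengths become ordinary analytic variables. Let $\ell_i$ be the infinite ones.

Their span over $\Q$, modulo bounded elements, is an ordered vector space of finite dimension. Choose a basis of positive elements $\tau_j$ adapted to its convex subspaces. Then, among the $\tau_j$ of one order of magnitude, the ratios to one of them have limits which are independent over $\Q$. Moreover
$$\ell_i=\sum_{\tau_j\lesssim\ell_i}n_{ij}\tau_j+t_i+o(1),\qquad t_i\in\R,$$
and we may assume $n_{ij}\in\mathbb Z$.

We add as new coordinates the $1/\tau_j$, these terms $o(1)$, and the differences $\tau_i/\tau_j-\lim\tau_i/\tau_j$ whenever the limit is finite. We also add the polynomial equations which define them. The solutions remain isolated. Now $\tau_j=1/x_j$ and the $\ell_i$ are functions of $x\in\R^n$.

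\step{2}{The inductive statement}
Let $\Lambda\in\R^*$ be equal to $1$ or positive infinite. Call $\tau_j$ or $\ell_i$ \emph{active} if it is $O(\Lambda)$ at $\bx$. Let $A$ be the ring generated by $\tau_j$ and $e^{\pm\tau_j}$ for the active $\tau_j$, and by all Dulac functions of $x$ near $0$ and of the active $\ell_i(x)$. It is stable under partial derivatives, and its elements are $O(e^{C\Lambda})$ at $\bx$. So
$$P=\{f\in A:\ |f(\bx)|\leq e^{-N\Lambda}\mbox{ for all }N\}$$
is a prime ideal. An inactive $\tau_j$ is \emph{visible} if $x_j\notin P$.

Suppose given $\zeta\in A$ with $-\log\zeta(\bx)\asymp\Lambda$, and $g=(g_1,\dots,g_r)\in P^r$ whose Jacobian $\Delta$ with respect to $r$ chosen coordinates is not in $P$. Let
$$S=\{g=0,\ \Delta\neq0\}.$$
Newton's method in the chosen coordinates gives $\bth\in S$ such that $\by=\bx-\bth$ is $O(e^{-N\Lambda})$ for all $N$.

A subset $O$ of $S$ is \emph{admissible} if it is defined by finitely many conditions of the forms
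$$u>0\quad(u\in A\setminus P,\ u(\bx)>0),\qquad e^{-\tau_j}<\zeta^N\quad(\tau_j\mbox{ visible}).$$
We always include conditions which keep us in the domains of the functions involved, and which make $\zeta$ and the active and visible $\tau_j$ positive. We say that $\Lambda$ is \emph{good} if $g$ and $\zeta$ can be chosen so that:
\begin{itemize}
\item[(I)] Every admissible $O$ has one connected component $O^*$ which contains $\bth$. This component contains an analytic curve $\gamma(t)\to0$ with the following property: for some tame field $\cH$ of order $\tau$, we have $f\circ\gamma\in\cH$ for all $f\in A$, and $\tau_j\circ\gamma\gg\tau$ for all visible $\tau_j$.
\item[(II)] Every $f\in P$ vanishes identically on some $O^*$.
\end{itemize}
The level $\Lambda=1$ is good, with $g=x$, $\zeta=\frac12$ and $\gamma=0$.

Let $\Lambda$ be good, and let $\F\subset\R^*$ be the real closure of the field generated by the $f(\bth)$, $f\in A$. Its nonzero elements have size $e^{O(\Lambda)}$. By (II), a semialgebraic relation between finitely many elements of $A$ which holds at $\bth$ holds on some $O^*$. So each element of $\F$ is an analytic function on some $O^*$, and the derivatives along $S$ act on $\F$. Moreover, by connectedness,
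\begin{equation}\label{identity}
\mbox{a function which is zero in $\F$ vanishes on every $O^*$ where it is analytic.}
\end{equation}

\step{3}{Expansions at the next level}
Suppose that $\by\neq0$ or that some $\tau_j$ is inactive. Let $\Lambda'\gg\Lambda$ be the smallest of $\log(1/|\by|)$ and the inactive $\tau_j(\bx)$. We shall prove that $\Lambda'$ is good. Primes refer to this level. There are two cases.

\emph{Exponential case.} Some $\tau_j$, say $\tau_1,\dots,\tau_d$, are comparable to $\Lambda'$. They are visible: otherwise $\theta_j=0$ and $\Lambda'\leq\log\tau_j$. Set $z_j=e^{-\tau_j(\theta)}$, $\omega_j=\lim\tau_j/\tau_1$ and $\zeta'=e^{-\tau_1}$. A \emph{base} is the graph $\{(\theta,z):\theta\in O^*\}$ over some $O^*$.

\emph{Free case.} There is no such $\tau_j$. Let $d=1$ and $\omega_1=1$, and let $z=z_1>0$ be a free variable, with $\bz=e^{-\Lambda'}$. Set $\zeta'=|g|^2$. A \emph{base} is a set
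$$\{(\theta,z):\ \theta\in O^*,\ z<\zeta(\theta)^N,\ z>e^{-\tau_j(\theta)/N}\mbox{ for all visible }\tau_j\},$$
where $O$ is small enough for these intervals to be nonempty.

In both cases the bases are connected and contain $(\bth,\bz)$. If $z^\alpha$ has positive weight and $0<\phi\in\F$, then $z^\alpha<\phi$ on some base. So an element of $\F[z^\Q]$ has the sign of its term of lowest weight, both at $(\bth,\bz)$ and on some base.

Let $\K$ be the completion of $\F[z^\Q]$ for the weight. It is a real closed field. Fix a rational $c>0$ with $|\by|<\bz_1^{2c}$. Let $R$ be the Tate algebra of the series $\sum a_\beta y^\beta$ in the $r$ chosen coordinates, with $a_\beta\in\K$ and $\operatorname{weight}(a_\beta)+c|\beta|\to\infty$.

For $f\in A'$, expand $f(\theta+y)$ in the newly active lengths, and then by Taylor's formula in $y$. This gives a ring homomorphism $f\mapsto\hat f\in R$ with the following properties, which follow from the definition of Dulac functions.
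\begin{itemize}
\item The coefficients of $\hat f$ are values at $\theta$ of polynomials in elements of $A$ and in the newly active $\tau_j$. For $f$ and all its derivatives, they are analytic on one common admissible set.
\item For each $N$, a finite truncation of $\hat f$ approximates $f(\theta+y)$ within $z_1^N$, for $|y|\leq z_1^c$ and $(\theta,z)$ in a suitable base.
\item The derivations $\pa_{x_i}$ act on $R$ and commute with $f\mapsto\hat f$. Indeed they are combinations of the $\pa_y$ and of the derivatives along $S$. The latter act on $\F$, and they multiply $z_j$ by an element of $\F$.
\end{itemize}
Let $\hat P\subset R$ be the ideal of the series whose truncations, evaluated at $(\bth,\bz,\by)$, become smaller than any power of $\bz_1$. It is prime, and $f\in P'$ if and only if $\hat f\in\hat P$.

\step{4}{The new equations}
Choose $g'\in(P')^{r'}$ whose Jacobian $\Delta'$ with respect to $r'$ of the variables $y$ is not in $P'$, with $r'\leq r$ maximal. For each other coordinate $x_i$, let $D_if$ be the Jacobian of $(g',f)$ with respect to these $r'$ variables and $x_i$. The derivations $D_i$ annihilate $g'$ and span the tangent space of $S'$. If $x_i$ is one of the variables $y$, then $D_iP'\subset P'$ by maximality.

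The algebra $R$ is noetherian and Jacobson, and its completions at maximal ideals are power series rings over finite extensions of $\K$; see \cite{BGR}. Let $I$ be the ideal generated by $P'$ in $R[1/\hat\Delta']/(\hat g')$. Each completion of this ring at a maximal ideal is a power series ring in the remaining variables $y$, in which $I$ is stable under all partial derivatives. So $I$ is locally either zero or the whole ring, that is, $I+\operatorname{Ann}I=(1)$. Since $P'$ is mapped into $\hat P$, there is $U\in R\setminus\hat P$ such that
\begin{equation}\label{formal}
U\hat f\in(\hat g')\qquad\mbox{for all }f\in P'.
\end{equation}
Applying $D_i$ to \eqref{formal}, we see that $D_iP'\subset P'$ for every $i$.

\step{5}{Proof of (I)}
Let $O'$ be admissible at the level $\Lambda'$. Let $u_1,u_2,\dots$ be the functions in its conditions of the first form, together with $\zeta'$, $\pm\Delta'$ and the series $\pm U$. Choose $M$ so that they exceed $2\bz_1^M$ at our point. Increase $M$ so that, on some base, the $C^2$ norms of these functions and of $g'$ on $|y|\leq z_1^c$ are at most $z_1^{-M}$. Take $N$ much larger than $M$, denote truncations of high order by a tilde, and set
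$$\mathcal Y(\theta,z)=\{y:\ |y|<z_1^{2c},\ \tilde u_i>z_1^M,\ |\tilde g'|<z_1^N\}.$$

For $(\theta,z)$ in a small base and $y\in\mathcal Y(\theta,z)$, Newton's method in the $r'$ variables moves $\theta+y$ by at most $z_1^{N/2}$, to a point $\mathbf n(\theta+y)\in S'$. This point depends analytically on $\theta+y$, and $\mathbf n(\bx)=\bth'$.

It belongs to $O'$. The conditions of the first form are clear. Those of the second form follow from $\zeta'\geq\frac12z_1^M$, as we now check. If $\tau_j$ was already visible, then $\tau_j\geq\frac12\tau_j(\theta)$ at this point, and $e^{-\tau_j(\theta)}$ is below any given power of $z_1$ on a small base. If it was not, then $\theta_j=0$ and $0<1/\tau_j\leq z_1^c$.

The set $\mathcal Y(\bth,\bz)$ is open and semialgebraic. Its semialgebraic component containing $\by$ is defined over the real closure of $\F(\bz)$, so it has a point over this field \cite{BCR}. That field embeds in $\K$, and hence $\F[z^\Q]$ is dense in it. So the component contains a point $y^0$ with coordinates in $\F[z^\Q]$, and $\by$ is joined to $y^0(\bth,\bz)$ by a path in $\mathcal Y(\bth,\bz)$.

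On a small base, $y^0(\theta,z)\in\mathcal Y(\theta,z)$. The image of this base under $\mathbf n(\theta+y^0)$ is a fixed connected subset of $O'$, and we have just joined $\bth'$ to it. This defines $(O')^*$.

Let $\gamma$ and $\cH$ be given by (I) for the set $O^*$ under this base. In the exponential case, the relations of Step 1 hold on $\gamma$ by \eqref{identity}. Since $\gamma\to0$, we get $\tau_j/\tau_1\to\omega_j$ on $\gamma$. We let $\cH'$ be the tame field built from $\cH$ and the $\tau_j\circ\gamma$. In the free case we take $\cH'=\cH$ and $z(t)=e^{-N_0\tau}$, with $N_0$ so large that $(\gamma,z)$ eventually lies in the base. In both cases we set
$$\gamma'=\mathbf n\big(\gamma+y^0(\gamma,z)\big).$$

We check that $f\circ\gamma'\in\cH'$ for $f\in A'$. Let $y$ have coordinates in $\cH'$, with $|y|\leq z_1^c$. By (T2) and \eqref{inOmega}, the point $\gamma+y$ and the active lengths stay in the complex domain of any given Dulac function, on a standard half plane. So $f(\gamma+y)$ is bounded there by a power of $1/|z_1|$. On the real axis, its expansion approximates it to any order by elements of $\cH'$. Hence $f(\gamma+y)\in\cH'$.

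Now $y^0(\gamma,z)$ has coordinates in $\cH'$, because $\cH$ is real closed. So all the Newton iterates have coordinates in $\cH'$. By (T2), the inequalities which ensure their convergence persist on a standard half plane, with the loss of a bounded power of $z_1$. So they converge uniformly there, and to every order on the real axis. Thus $\gamma'$ has coordinates in $\cH'$, and $f\circ\gamma'\in\cH'$.

Finally let $\tau_j$ be visible at the level $\Lambda'$. If it was not visible before, then $\tau_j\circ\gamma'\geq z_1^{-c}$. If it was, then $\tau_j\circ\gamma'\asymp\tau_j\circ\gamma$; in the exponential case $\tau_1/\tau_j$ is a coordinate, so it tends to zero on $\gamma$. In all cases $\tau_j\circ\gamma'$ is much larger than the order of $\cH'$. This proves (I).

\step{6}{Proof of (II)}
Newton's method in $\K$, started at $y^0$, gives $\hat y\in\K^r$ with $\hat g'(\hat y)=0$ and $U(\hat y)\neq0$. By \eqref{formal}, $\hat f(\hat y)=0$ for all $f\in P'$.

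Fix $f\in P'$, and take $O'$ inside its domain. The coefficients of $\hat f(\hat y)$ are polynomials in the coefficients of $\hat f$, $\hat g'$ and $y^0$, and in the inverse of the leading coefficient of $\hat\Delta'(y^0)$. We choose the base so that all of these are analytic on $O^*$. The same base serves for all the $D^\alpha f$. By \eqref{identity}, every coefficient of $\hat f(\hat y)$ vanishes on $O^*$, and in particular on $\gamma$.

In the exponential case these coefficients, composed with $\gamma$, form the expansion of $f\circ\gamma'$. So $f\circ\gamma'=0$ by (T1). In the free case, fix $\theta\in O^*$. The function $z\mapsto f(\mathbf n(\theta+y^0(\theta,z)))$ is analytic from $0$ to the upper end of the interval of the base, since the lower bound on $z$ was not used in Newton's method. Near $0$ it is the sum of a convergent Puiseux series with zero coefficients. So again $f\circ\gamma'=0$.

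The same argument applies to all the $D^\alpha f$, which lie in $P'$ by Step 4. So $f|_{S'}$ vanishes to infinite order at the points of the analytic curve $\gamma'$, and hence vanishes on $(O')^*$. The level $\Lambda'$ is therefore good.

\step{7}{Conclusion}
In the free case we have $r'<r$. Indeed $\hat g'$ does not involve $z$. If $r'=r$, applying $z\pa_z$ to $\hat g'(\hat y)=0$ gives $z\pa_z\hat y=0$. Then $\hat y=0$, since it has positive weight. But $\hat\zeta'(\hat y)\neq0$ by construction, whereas $\hat\zeta'(0)=|g(\theta)|^2=0$.

The exponential case occurs only finitely many times, so the process stops. At the last level all the $\tau_j$ are active and $\bx=\bth\in S$. The first step was free, because $\log(1/|\bx|)\leq\log\tau_j\ll\tau_j$. So $S$ has positive dimension. The equations of the system belong to $P$, and by (II) they vanish on a neighbourhood of $\bx$ in $S$. Hence the solutions are not isolated. This contradiction proves Proposition \ref{finite}, and with it Theorem \ref{omin}. \qed

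\end{document}
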